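\documentclass[11pt]{article}

\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{\mathsf T}
\newcommand{\PP}{\mathsf P}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The terminal leave of random greedy matching\\ in every regular linear hypergraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be any $D$-regular linear $r$-graph on $N$ vertices, where $r\ge3$ is fixed and $D\to\infty$. We prove that the number of vertices left uncovered by random greedy matching is asymptotic in $L^2$ to $N((r-1)D)^{-1/(r-1)}$. This is a sharp form of a conjecture of Alon, Kim and Spencer. Keevash obtained the same asymptotic under assumptions on size, short cycles and stability; we need none of them. The result extends to nearly regular hypergraphs of bounded codegree. For arbitrary maximum codegree $L$ we show that the expected leave is $O(N(L/D)^{1/(r-1)})$, doubling the exponent of Bennett and Bohman.
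\end{abstract}

\section{Introduction}

In random greedy matching we are given a hypergraph $\Gamma$ and keep selecting a uniformly random edge disjoint from all earlier selections, until this is impossible. Let $Z_\Gamma$ be the number of vertices left uncovered. Fix $r\ge3$. We prove that, for arbitrary $D$-regular linear $r$-graphs on $N$ vertices,
\begin{equation}\label{eq:intro}
 \frac{Z_\Gamma}{N((r-1)D)^{-1/(r-1)}}\xrightarrow{L^2}1\qquad\text{as }D\to\infty .
\end{equation}
Alon, Kim and Spencer~\cite{AKS} conjectured that $Z_\Gamma$ is at most $ND^{-1/(r-1)}$ up to a power of $\log D$; see also the survey~\cite{survey}. Spencer~\cite{Spencer95} and R\"odl and Thoma~\cite{RT} had proved the bound $o(N)$. After work of Grable~\cite{Grable} and Wormald~\cite{Wormald}, the best general estimate was $N(L/D)^{1/(2r-2)+o(1)}$, due to Bennett and Bohman~\cite{BB}, for codegrees at most $L=D/(\log N)^{\omega(1)}$. The conjectured exponent was reached for triangle removal by Bohman, Frieze and Lubetzky~\cite{BFL}, and for strictly balanced removal processes by Joos and K\"uhn~\cite{JK}. Recently OpenAI~\cite{OpenAI} and Keevash~\cite{Keevash} found the constant for triangle removal, and Keevash did so for all strictly balanced hypergraphs. His general matching theorem \cite[Theorem~3.1]{Keevash} gives \eqref{eq:intro} when $N$ is polynomial in $D$, very few edges lie on short cycles, and the linearised survival equations are stable.

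Theorem~\ref{thm:sharp} below removes all three assumptions. It allows bounded codegrees and, for convergence in $L^1$, degrees $D+o(\sqrt D)$; for $r=3$ this tolerance is best possible. It contains the triangle removal asymptotic $n^{3/2}/(2\sqrt2)$, with a proof that does not use \cite{BFL,JK}, and extends it to every host graph in which the edges lie in nearly equally many triangles. For arbitrary codegrees, Theorem~\ref{thm:upper} gives $\E Z_\Gamma=O(N(L/D)^{1/(r-1)})$. Thus the unmodified greedy process does at least as well as the semi-random constructions of Vu~\cite{Vu} (in terms of $L$) and of \cite{AKS}, and it saves the factor $\log^{3/2}D$ that the latter loses when $r=3$.

\subsubsection*{Scope and attribution}

We obtain the exact constant only for bounded codegrees. So we do not recover the removal theorem of \cite{Keevash} for patterns such as $K_4$, whose copies in the complete graph have unbounded codegree. His matching theorem also tolerates larger degree errors when stability holds.

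From \cite{Keevash} we take the logarithmic clock, the linearised equation with its tripartite mode, and the independent cover with its cavity equations. Equalising the removal rates of vertices is an idea from \cite{AKS,Spencer97}. There it modifies the algorithm, whereas here it only defines an auxiliary process. Comparing a solution with an approximate solution by means of an energy is a standard method for differential equations. We also use a sensitivity bound of Censor-Hillel, Haramaty and Karnin~\cite{CHK}.

\subsubsection*{Contents of the paper}

Section~\ref{sec:motivation} explains the ideas informally and is not used in the proofs. Part~I proves the matching theorems. Part~II gives the applications and the examples showing sharpness.

\section{Motivation and proof strategy}\label{sec:motivation}

\subsection{How unstable can the process be?}

Put $b=r-1$. Choose the clock so that at time $t$ a proportion $e^{-t}$ of the vertices should remain, with degrees near $a=De^{-bt}$. The relative degree errors $x_v$ roughly satisfy $x'=-\T x+\text{noise}$, where $\T$ is the current adjacency operator divided by $a$. Its row sums are about $b$, so in the supremum norm errors can grow like $e^{bt}$. An error $D^{-1/2}$ then becomes macroscopic when $e^{-t}=D^{-1/2b}$, which is the barrier in \cite{BB}.

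However, adding the degrees to the diagonal of an adjacency matrix gives the quadratic form $\sum_A(\sum_{v\in A}x_v)^2\ge0$, where $A$ runs over the edges. So the eigenvalues of $\T$ are essentially at least $-1$, and in mean square errors grow at most like $e^t$. The process should end when $e^t\approx D^{1/b}$, with an error $D^{1/b-1/2}$. This is small for $r\ge4$ and borderline for $r=3$.

\subsection{An energy in place of stability}

A mean-square estimate cannot exclude a few vertices with very atypical degrees, for which the linearisation fails. We therefore look for a function $\Phi(x)\asymp x^2$ such that, without noise, the average of $\Phi(x_v)$ grows at most like $e^{bt}$ \emph{however large the errors are}. This reduces to an inequality in $r$ real variables, one for each vertex of an edge. For $r\ge4$ we can take $\Phi(x)=x^2$. For $r=3$ we add a smoothed copy of $|x|$.

\subsection{Subtracting the noise}

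The noise has variance of order $1/a$, which also grows like $e^{bt}$, so an energy estimate for $x$ itself is not accurate enough. We couple the process with one in which every vertex disappears at rate exactly $1$. From the latter we build an approximate solution $M$, and we apply the energy estimate to $x-M$.

It then remains to see that $M$ has little weight in the unstable directions. Each step removes a whole edge, so a direction with eigenvalue $\lambda-1$ receives noise of variance proportional to $\lambda$. This variance is amplified by $e^{2(1-\lambda)t}$, and $\lambda e^{-2\lambda t}\le1/t$. This gain of a factor $\log D$ settles the case $r=3$.

\subsection{The terminal phase}

We stop when $a$ is a large constant. By then almost all short cycles have disappeared, so the remainder of the process is described by the cavity equations of \cite{Keevash}. The same energy inequality shows that their solution stays near the homogeneous one.

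\part{Random greedy matching}

In Section~\ref{sec:main} we state the theorems and reduce them to two propositions and two lemmas. Section~\ref{sec:energy} proves the energy inequality. Sections~\ref{sec:regularised} and~\ref{sec:handoff} follow the process until the degrees are bounded, and Sections~\ref{sec:cover} and~\ref{sec:slow} treat the terminal phase.

\section{The matching theorems and the handoff}\label{sec:main}

\subsection{The random greedy matching theorems}

Fix $r\ge3$ and put $b=r-1$. The codegree of two distinct vertices is the number of edges containing both. We write $A-v$ for $A\setminus\{v\}$, and $x^\pm=\max(\pm x,0)$.

\begin{theorem}[Sharp leave]\label{thm:sharp}
Fix $L\ge1$. Let $\Gamma$ run through a sequence of $r$-graphs without repeated edges, with $N$ vertices and all codegrees at most $L$. Suppose that $D\to\infty$ and that all degrees are $D+o(D^{1/2})$, uniformly. Then
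\[
 \frac{Z_\Gamma}{N(bD)^{-1/b}}\longrightarrow1\quad\text{in }L^1 .
\]
If the degrees are $D+O(D^{1/2-c})$ for some fixed $c>0$, the convergence holds in $L^2$.
\end{theorem}

\begin{theorem}[Arbitrary codegrees]\label{thm:upper}
Let $L\ge1$ and let $\Gamma$ be an $r$-graph on $N$ vertices, possibly with repeated edges. If all codegrees are at most $L$ and all degrees are within $\sqrt{LD}$ of $D$, then $\E Z_\Gamma\le C_rN(L/D)^{1/b}$.
\end{theorem}

\subsection{The handoff}

Let $\Gamma$ be as in Theorem~\ref{thm:upper}; this includes Theorem~\ref{thm:sharp} for large $D$. Constants $C$ and implicit constants depend only on $r$, and on any fixed moment order or set size, unless we say otherwise. Put
\[
 q=e^{-t},\qquad a=De^{-bt},\qquad \beta=L/a=\beta_0e^{bt},\qquad
 \delta=\max_v|d_\Gamma(v)/D-1|\le\sqrt{\beta_0}.
\]
Let $W=W_t$ be the set of uncovered vertices when each edge inside $W$ is selected at rate $1/a$. This is random greedy matching run in continuous time. For $v\in W$ define
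\begin{equation}\label{eq:xT}
 x_v=\frac{d_{\Gamma[W]}(v)}a-1,\qquad
 (\T f)_v=\frac1a\sum_{A:\,v\in A\subseteq W}\ \sum_{u\in A-v}f_u,
\end{equation}
and write $\av f=(Nq)^{-1}\E\sum_{v\in W}f_v$. We only consider times with $\beta\le\beta_*$, for a small constant $\beta_*=\beta_*(r)$. Then $t\sqrt{\beta_0}\le C$. Also $NL\ge b\,d_\Gamma(v)\ge D$, so $Nq\ge1/\beta$.

\begin{proposition}[Handoff]\label{prop:handoff}
There is an adapted process $(M_v)_{v\in W}$, defined using auxiliary randomness, such that $|M_v|\le\beta^{2/5}$ and the following hold whenever $\beta\le\beta_*$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\av{(x-M)^2}\le C(\delta^2e^{bt}+\beta^{1.15})$ and $\av{x^2}\le C\beta$.
\item $\E\bigl||W|-Nq\bigr|\le CNq\sqrt\beta$.
\item If $\beta_0\to0$ and $t$ is chosen to keep $\beta$ fixed, then $\av{(\T M)^2}\le C\beta^{1.3}+o(1)$.
\end{enumerate}
\end{proposition}

Let $G$ be a finite $r$-graph. Following \cite[Section~3]{Keevash}, the \emph{independent cover} at $v$ is obtained by unfolding the incidence graph of $G$ into a tree rooted at $v$, and giving the edge occurrences independent uniform priorities in $[0,1]$. Run greedy matching on it in order of priority. Let $m_v(s)$ be the probability that the root is not covered before priority $s$.

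\begin{proposition}[Independent model]\label{prop:cover}
Let $\eta>0$ and let $a$ be large in terms of $r$ and $\eta$. Let $G$ be an $r$-graph on $n$ vertices, and define $x,\T$ by \eqref{eq:xT} with $G$ in place of $\Gamma[W]$. Suppose there are numbers $|M_v|\le a^{-3/8}$ with
\begin{equation}\label{eq:coverhyp}
 \sum_v\bigl((x_v-M_v)^2+(\T M)_v^2\bigr)\le a^{-1.1}n .
\end{equation}
Then $\sum_vm_v(1)=(1\pm\eta)\,n(ba)^{-1/b}$.
\end{proposition}

In the next two lemmas $\Gamma$ is as in Theorem~\ref{thm:sharp}, and $Q=(bD)^{-1/b}$. A cycle means a cycle of the incidence graph, and its length is the number of edges of $\Gamma$ on it.

\begin{lemma}[Pruning]\label{lem:prune}
Let $t$ be the time at which $a$ takes a fixed value, at least $L/\beta_*$. For every $\xi>0$ there is $K$ such that the following holds for every $R$ and all large $D$. We can delete from $\Gamma[W_t]$ a set of edges of expected size at most $\xi Nq$, leaving maximum degree at most $K$ and no cycle of length at most $R$.
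\end{lemma}

\begin{lemma}[Uniform integrability]\label{lem:UI}
The variables $Z_\Gamma/(NQ)$ are uniformly integrable. Under the stronger degree hypothesis of Theorem~\ref{thm:sharp}, so are their squares.
\end{lemma}

Finally, consider the greedy independent set of any graph with respect to a uniformly random vertex order. By \cite[Theorem~1]{CHK}, deleting one vertex changes the membership of at most one vertex in expectation. We apply this repeatedly to a line graph. If $G$ arises from an $r$-graph $G'$ by deleting $j$ edges, and both use the same priorities, then
\begin{equation}\label{eq:CHK}
 \E|Z_G-Z_{G'}|\le rj .
\end{equation}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:upper}, assuming Proposition~\ref{prop:handoff}]
The result is trivial if $\beta_0>\beta_*$. Otherwise choose $t$ with $\beta=\beta_*$. Then $\E Z_\Gamma\le\E|W_t|\le CNq=CN(\beta_0/\beta_*)^{1/b}$.
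\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}, assuming Propositions~\ref{prop:handoff}, \ref{prop:cover} and Lemmas~\ref{lem:prune}, \ref{lem:UI}]
By Lemma~\ref{lem:UI} it suffices to prove convergence in probability. Fix a small $\eta>0$, and stop at the time $t$ when $a$ equals a constant that is large in terms of $r,L,\eta$. Then $|M_v|\le a^{-3/8}$ and $\delta^2e^{bt}=\delta^2D/a\to0$. Put $n=|W_t|$ and $z=x-M$. By Proposition~\ref{prop:handoff} and Markov's inequality, for large $D$ we have with probability at least $1-\eta$
\[
 n=(1\pm\eta)Nq,\qquad \sum_{v\in W_t}\bigl(z_v^2+(\T M)_v^2\bigr)\le a^{-1.12}n .
\]
Take $\xi$ small in terms of $a$ and $\eta$. Take $K$ from Lemma~\ref{lem:prune}, then $\ell$ with $(rK)^\ell/\ell!\le\xi$, and $R=2\ell+2$. Let $G$ be the pruned hypergraph, on the same vertex set $W_t$. With probability at least $1-\eta$, the number $j$ of deleted edges is at most $\xi Nq/\eta$. Condition on a history for which both events hold.

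A vertex that loses no edge keeps its values of $z_v$ and $(\T M)_v$. If $v$ loses an edge then $z_v$ decreases but remains at least $-2$, so $z_v^2$ increases by at most $4$. The new value of $(\T M)_v^2$ is at most $b^2a^{-3/4}(2+|z_v|)^2\le1+z_v^2$, where $z_v$ is the old value. So for $G$ the sum in \eqref{eq:coverhyp} is at most $2a^{-1.12}n+5rj\le a^{-1.1}n$. Since $q(ba)^{-1/b}=Q$, Proposition~\ref{prop:cover} gives $\sum_vm_v(1)=(1\pm3\eta)NQ$.

Whether $v$ is covered in $G$ depends only on the edges reached from $v$ by chains of successively intersecting edges with decreasing priorities. Both in $G$ and in the cover, such a chain of $\ell$ edges exists with probability at most $(rK)^\ell/\ell!\le\xi$. If there is none, the answer can be computed from the edges within $\ell$ steps of $v$, and these form the same hypertree in $G$ and in the cover. Each of these local answers is independent of all but $O_{K,\ell}(1)$ others. Hence
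\[
 \E\Bigl|Z_G-\sum_vm_v(1)\Bigr|\le2\xi n+O_{K,\ell}(\sqrt n).
\]
By \eqref{eq:CHK} also $\E|Z_\Gamma-Z_G|\le rj$. As $Nq\ge q/\beta_0\to\infty$ and $\xi$ is small, we obtain $Z_\Gamma=(1\pm4\eta)NQ$ with conditional probability at least $1-\eta$.
\end{proof}

\section{The energy inequality}\label{sec:energy}

Call $\Phi:\mathbb R\to\mathbb R$ \emph{admissible} if it is convex with Lipschitz derivative, $\Phi(0)=\Phi'(0)=0$, and $\Phi(z)\ge z^2$. Then $\Phi(z)\le C_1z^2$ and $|\Phi'(z)|\le2C_1|z|$ for some constant $C_1$.

\begin{lemma}[Energy inequality]\label{lem:energy}
There is an admissible $\Phi$, depending only on $r$, with the following property. Give the vertices and edges of an $r$-graph weights $m_v>0$ and $H_A\ge0$, and put
\[
 1+x_v=\frac1{m_v}\sum_{A\ni v}H_A,\qquad
 (\T f)_v=\frac1{m_v}\sum_{A\ni v}H_A\sum_{u\in A-v}f_u .
\]
If $|z_v-x_v|\le\eps\le1$ for all $v$, then
\[
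 -\sum_vm_v\bigl(x_v\Phi(z_v)+\Phi'(z_v)(\T z)_v\bigr)\le(b+C\eps)\sum_vm_v\Phi(z_v).
\]
\end{lemma}

\begin{lemma}[One edge]\label{lem:edge}
There is an admissible $\Phi$ such that, for all $x\in(-1,\infty)^r$,
\[
 \mathcal D(x):=\sum_i\frac{b+x_i}{1+x_i}\,\Phi(x_i)+\sum_{i\ne j}\Phi'(x_i)x_j\ge0 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:energy}, assuming Lemma~\ref{lem:edge}]
We claim that, for a small constant $\theta>0$ and all $z\in[-2,\infty)^r$,
\[
 \sum_i\frac{(b-1)\Phi(z_i)}{\max(1+z_i,\theta)}+\sum_i\Phi(z_i)+\sum_{i\ne j}\Phi'(z_i)z_j\ge0 .
\]
If every $1+z_i\ge\theta$ this is Lemma~\ref{lem:edge}. Otherwise the first sum is at least $1/(4\theta)$. A negative product $\Phi'(z_i)z_j$ involves a coordinate in $[-2,0)$, so the other two sums total at least $\sum_iz_i^2-C(1+\max_i|z_i|)\ge-C$. This proves the claim. Apply it to each edge $A$, multiply by $H_A$, and sum. The lemma follows because $(1+x_v)/\max(1+z_v,\theta)\le1+\eps/\theta$.
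\end{proof}

In the proof of Lemma~\ref{lem:edge} we write $P=\sum_ix_i^+$, $R=\sum_ix_i^-$ and $S=P-R$.

\begin{proof}[Proof of Lemma~\ref{lem:edge} for $r\ge4$]
Take $\Phi(x)=x^2$ and put $\kappa=b-2$, so that
\[
 \mathcal D(x)=\sum_ix_i^2\,\frac{\kappa-x_i}{1+x_i}+2S^2 .
\]
We may assume $P>\kappa$, so there are at most $b$ negative coordinates. The positive coordinates contribute at least $-P^2(P-\kappa)/(1+P)\ge-P(P-\kappa)$ to the sum. By convexity of $y^2(\kappa+y)/(1-y)$ on $[0,1)$, the negative ones contribute at least $\gamma R^2$, where $\gamma=(\kappa+R/b)/(b-R)$. Hence
\[
 \mathcal D(x)\ge P^2-(4R-\kappa)P+(2+\gamma)R^2 .
\]
We may assume $R>0$. With $u=\kappa/R$, it suffices to show $2-u/2\le\sqrt{2+\gamma}$. If $u\ge1$ this follows from $\gamma\ge\kappa/b\ge1/3$. If $u<1$ then $(2-u/2)^2\le4-7u/4$, and by Cauchy--Schwarz
\[
 \gamma+\frac{7u}4\ge\kappa\Bigl(\frac{1+1/b}{b-R}+\frac{7/4}R\Bigr)
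 \ge\frac\kappa b\Bigl(\sqrt{1+1/b}+\sqrt{7/4}\Bigr)^2>2 .
\]
Indeed, the last expression exceeds $2.04$ for $b=3$ and $2.6$ for $b\ge4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:edge} for $r=3$]
Choose a small absolute constant $c_0$, and then a much smaller $\sigma>0$. Let $c_s(x)=\max(-s,\min(s,x))$. Take $\Phi(x)=x^2+\phi(x)$, where $\phi(0)=0$ and $\phi'(x)=2\sigma^{-2}\int_0^\sigma c_s(x)\,ds$. Then $|x|-\sigma\le\phi(x)\le\min(|x|,x^2/\sigma)$, and
\[
 \Psi(x):=2\phi(x)-x\phi'(x)=\frac2{\sigma^2}\int_0^\sigma s(|x|-s)^+\,ds
 =\begin{cases}|x|^3/(3\sigma^2),&|x|\le\sigma,\\ |x|-2\sigma/3,&|x|\ge\sigma.\end{cases}
\]
Rearranging the definition of $\mathcal D$ gives
\begin{equation}\label{eq:D3}
 \mathcal D(x)=\sum_i\Bigl(\Psi(x_i)-\frac{x_i\Phi(x_i)}{1+x_i}\Bigr)+2S^2+S\sum_i\phi'(x_i).
\end{equation}
For $x\ge0$ we have $x\Phi(x)/(1+x)\le\min(x^2,2x^3/\sigma)$. Let $\mu\ge\nu$ be the two largest of the $|x_i|$. We claim that
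\begin{equation}\label{eq:clip}
 S\sum_i\phi'(x_i)\ge-\min(\Psi(\mu),|S|).
\end{equation}
Fix $s$ with $S\sum_ic_s(x_i)<0$; by symmetry say $S>0>\sum_ic_s(x_i)$. Then some coordinate, say $x_1$, exceeds $s$. So $\sum_ic_s(x_i)\ge-s$ and $c_s(x_2)+c_s(x_3)<-s$. The latter forces $x_2+x_3<-s$, whence $S<\mu-s$. Thus $S\sum_ic_s(x_i)\ge-s\min((\mu-s)^+,|S|)$ for every $s$, and integrating gives \eqref{eq:clip}.

Using the first alternative in \eqref{eq:clip}, we have
\[
 \mathcal D(x)\ge\Psi(\nu)+2S^2-\sum_i\min(x_i^2,2|x_i|^3/\sigma).
\]
If $\nu\le\mu/20$, then $2S^2\ge1.62\mu^2\ge\sum_ix_i^2$. If $\nu>\mu/20$ and $\mu\le c_0$, then $\Psi(\nu)\ge20^{-3}\min(\mu,\mu^3/\sigma^2)/3\ge3\min(\mu^2,2\mu^3/\sigma)$. In both cases $\mathcal D(x)\ge0$.

Now suppose $\mu>c_0$. For $0\le y<1$ we have $y\Phi(y)/(1-y)\ge y^2/(1-y)-\sigma$, since $y(y^2-\sigma)/(1-y)\ge-\sigma$. So \eqref{eq:D3} and the second alternative in \eqref{eq:clip} give $\mathcal D(x)\ge\mathcal D_0-6\sigma$, where
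\[
 \mathcal D_0=2\min(P,R)-P^2+2S^2+\sum_i\frac{(x_i^-)^2}{1-x_i^-}.
\]
If $P\ge R$ then $P>c_0$ and at most two coordinates are negative. The last sum is then at least $R^2/(2-R)$, and
\[
 \mathcal D_0\ge(P-2R)^2+R\,\frac{4-5R+2R^2}{2-R}\ge(P-2R)^2+\frac{7R}{16}.
\]
If $P<R$ then $R>c_0$ and $P<2$, so $\mathcal D_0\ge2P-P^2+R^2/3\ge c_0^2/3$. In both cases $\mathcal D_0$ is at least a positive constant depending only on $c_0$, which exceeds $6\sigma$.
\end{proof}

\section{The regularised process}\label{sec:regularised}

\subsection{The approximate solution}

We couple $W$ with a second decreasing set $U$, starting from $U_0=V(\Gamma)$.
\begin{itemize}
\item When an edge $A$ is selected, each $u\in A\cap U$ leaves $U$ independently with probability $\min(1,1/(1+x_u))$.
\item In addition, each $u\in U$ leaves $U$ on its own, at rate $x_u^-$ if $u\in W$ and at rate $1$ otherwise.
\end{itemize}
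Thus every vertex of $U$ leaves at rate exactly $1$, and at most $r$ leave at once. For $u\ne v$, the transitions in which $u$ leaves $U$ and $v$ leaves $U$ or $W$ have total rate at most $\beta$. A vertex $u\in W\cap U$ leaves only $U$ at rate $x_u^-$, and only $W$ at rate $x_u^+$.

The \emph{drift} of an adapted process is its time derivative plus the sum over transitions of rate times jump. Its \emph{variance rate} is the sum of rate times squared jump. Put $w_u=e^t\one[u\in U]$, which is a martingale, and $w_S=\prod_{u\in S}w_u$.

Let $\PP$ be the matrix with zero diagonal whose $(u,v)$ entry is the codegree of $u,v$ in $\Gamma$ divided by $D$. Let $\one_u$ be the unit vector at $u$. For every $v\in V(\Gamma)$ define
\[
 \hat d_v=\frac1D\sum_{A\ni v}w_{A-v},\qquad y_v=\hat d_v-\frac{d_\Gamma(v)}D,\qquad
 \chi=y-\PP(w-1),
\]
\[
 g(t)=\int_0^t\PP e^{-(t-s)\PP}\,dw(s),\qquad M^0=\chi+g .
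\]
Then $M^0(0)=0$ and
\begin{equation}\label{eq:dM}
 dM^0=dy-\PP g\,dt .
\end{equation}
Sums over $(A,u)$ run over $A\ni v$ and $u\in A-v$. The extent to which $M^0$ fails to solve the linearised equation on $\Gamma[U]$ is measured by
\[
 F_v=\frac1D\sum_{(A,u)}w_{A-v}M^0_u-(\PP g)_v=\frac1D\sum_{(A,u)}\bigl(w_{A-v}M_u^0-g_u\bigr).
\]

For a set $S$ of bounded size, let $\Prb^S$ be the law obtained by suppressing all transitions that remove a vertex of $S$ from $U$. Write $\|\cdot\|_{p,S}$ for the norm of $L^p(\Prb^S)$. The suppressed transitions have total rate $|S|-\theta$, where $0\le\theta\le|S|^2\beta$. So for $Y$ determined by time $t$,
\begin{equation}\label{eq:pin}
 \E[w_SY]=\E^S\bigl[e^{\int_0^t\theta}\,Y\bigr],\qquad 1\le e^{\int_0^t\theta}\le1+C\beta .
\end{equation}
In particular $\E w_S=1+O(\beta)$.

\begin{lemma}[Approximate solution]\label{lem:approx}
For fixed $p$, every $v$ and every $S$ with $|S|\le r$:
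\begin{enumerate}[label=\textup{(\alph*)}]
\item $\|\hat d_v\|_{p,S}\le C$, and each of $y_v$, $M_v^0$, $(\PP g)_v$ has $\|\cdot\|_{p,S}$-norm at most $C\sqrt\beta$;
\item $\E^vF_v^2\le C\beta^2$.
\end{enumerate}
\end{lemma}

\subsection{Moments}

\begin{proof}[Proof of Lemma~\ref{lem:approx}(a)]
Suppose that $c_j\ge0$ are deterministic and that the sets $B_j$ have a common size $i\le r$. If $\sum_jc_j\le K$ and $e^{it}\sum_{j:u\in B_j}c_j\le K$ for all $u$, then
\begin{equation}\label{eq:sum}
 \Bigl\|\sum_jc_jw_{B_j}\Bigr\|_{p,S}\le CK .
\end{equation}
To see this, expand an integer power and choose the indices in turn. An index whose set meets $S$ or an earlier set contributes $O(K)$, using $w_{B_j}\le e^{it}$. The other sets are disjoint from each other and from $S$, so \eqref{eq:pin} bounds the expectation of their product. In particular $\|\hat d_v\|_{p,S}\le C$.

We use the Burkholder--Rosenthal inequality: for $p\ge2$, a jump martingale started at $0$, with jumps at most $J$ and integrated variance rate $\mathcal V$, has $L^p$ norm $O(\|\mathcal V\|_{p/2}^{1/2}+J)$. Passing from $\Prb$ to $\Prb^S$ changes a drift by at most $|S|$ times the largest jump.

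The jumps of $y_v$ are at most $r\beta$. Under $\Prb$, its drift and its variance rate are both $O(\beta\hat d_v)$. Since $\int_0^t\beta\le\beta(t)$, we obtain $\|y_v\|_{p,S}\le C\sqrt\beta$.

Next, for any vector $h$ we have
\begin{equation}\label{eq:psd}
 0\le\frac1D\sum_A\Bigl(\sum_{u\in A}h(u)\Bigr)^2\le h\cdot(\PP+1+\delta)h .
\end{equation}
As $\delta t\le C$, it follows that $\|e^{-\tau\PP}\|_{2\to2}\le Ce^\tau$ for $0\le\tau\le t$. The entries of $\PP$ are at most $\beta_0$ and its row sums at most $2b$, so $\|\PP\one_u\|_2^2\le C\beta_0$. Also $\PP e^{-\tau\PP}=\PP-\int_0^\tau\PP e^{-\tau'\PP}\PP\,d\tau'$. Therefore each of $h(s)=\PP\one_u$, $\PP e^{-(t-s)\PP}\one_u$ and $\PP^2e^{-(t-s)\PP}\one_u$ satisfies
\begin{equation}\label{eq:h}
 \|h(s)\|_2^2\le C\beta_0e^{2(t-s)},\qquad \|h(s)\|_\infty\le C\beta_0e^{t-s}.
\end{equation}
For such $h$, the $\Prb$-martingale $\int_0^sh\cdot dw$ has jumps $O(\beta_0e^t)$. Its variance rate is at most $re^s\sum_ih(i)^2w_i$, and by \eqref{eq:sum}
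\begin{equation}\label{eq:hvar}
 \Bigl\|re^s\sum_ih(i)^2w_i\Bigr\|_{p,S}\le C\beta_0e^{2t-s}.
\end{equation}
Hence, for $s\le t$,
\begin{equation}\label{eq:linear}
 \Bigl\|\int_0^sh\cdot dw\Bigr\|_{p,S}\le C\bigl(\sqrt{\beta_0}\,e^t+(1+t)\beta_0e^t\bigr)\le C\sqrt{\beta(t)} .
\end{equation}
The three choices of $h$ give the required bounds for $\PP(w-1)$, $g$ and $\PP g$.
\end{proof}

By \eqref{eq:pin}, Cauchy--Schwarz and the bound on $\hat d_v$, any random variables $Y_u\ge0$ satisfy
\begin{equation}\label{eq:avg}
 \E^v\frac1D\sum_{(A,u)}w_{A-v}Y_u\le C\max_{(A,u)}\E^AY_u,\qquad
 \Bigl\|\frac1D\sum_{(A,u)}w_{A-v}Y_u\Bigr\|_{2,v}\le C\max_{(A,u)}\|Y_u\|_{4,A}.
\end{equation}

\subsection{The forcing term}

\begin{proof}[Proof of Lemma~\ref{lem:approx}(b)]
Fix $v$ and $t$. In this proof the running time is $s\le t$, and $\beta$ means $\beta(s)$. Put
\[
 h_u=\PP e^{-(t-s)\PP}\one_u,\quad \tilde g_u=\int_0^sh_u\cdot dw,\quad \tilde M_u=\chi_u+\tilde g_u,\quad
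 \tilde F=\frac1D\sum_{(A,u)}\bigl(w_{A-v}\tilde M_u-\tilde g_u\bigr).
\]
Then $\tilde F(0)=0$ and $\tilde F(t)=F_v(t)$. By \eqref{eq:linear} and part (a), $\|\tilde M_u\|_{p,S}\le C\sqrt{\beta(t)}$. The jumps of $\tilde M_u$ are $O(J)$, where $J=\beta+\beta_0e^t$, and $\int_0^tJ\,ds\le C\beta(t)$.

Under $\Prb$, the drifts of $w_{A-v}$, $\tilde M_u$ and $\tilde g_u$ are $O(\beta w_{A-v})$, $O(\beta\hat d_u)$ and $0$. Simultaneous jumps add $O(Jw_{A-v})$ to the drift of $w_{A-v}\tilde M_u$. So by \eqref{eq:avg} the $\Prb$-drift of $\tilde F$ has $\|\cdot\|_{2,v}$-norm $O(J)$.

Let $\mathcal Q$ be the variance rate of $\tilde F$, including the transitions suppressed by $\Prb^v$. These have total rate $1$, so suppressing them changes the drift by at most $\sqrt{\mathcal Q}$. It therefore suffices to show that
\begin{equation}\label{eq:Qgoal}
 \E^v\mathcal Q\le C\beta(t)^2e^{-(t-s)} .
\end{equation}
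Consider a transition removing a set $R$ from $U$, and write $\Delta$ for the jumps. We have
\[
 \Delta\tilde F=\frac1D\sum_{(A,u)}\Bigl(\Delta w_{A-v}\,(\tilde M_u+\Delta\tilde M_u)+(w_{A-v}-1)\Delta\tilde g_u+w_{A-v}\Delta\chi_u\Bigr).
\]
We bound the contributions of the three terms separately.

\medskip\noindent\textbf{The first term.}
Since $D^{-1}\sum|\Delta w_{A-v}|\le C\beta$, Cauchy--Schwarz bounds its contribution to $\mathcal Q$ by $C\beta D^{-1}\sum w_{A-v}(|\tilde M_u|+J)^2$. By \eqref{eq:avg} this has expectation $O(\beta\,\beta(t))$.

\medskip\noindent\textbf{The second term.}
It equals $-e^s\sum_{i\in R}\Xi_i$, where
\[
 \Xi_i=\frac1D\sum_{A\ni v}c_A(i)(w_{A-v}-1),\qquad c_A(i)=\sum_{u\in A-v}h_u(i).
\]
So it contributes at most $re^{2s}\sum_{i\in U}\Xi_i^2$. Write $\Xi_i=\Xi_i'+\Xi_i''$, where $\Xi_i''$ collects the edges with $i\in A-v$. By \eqref{eq:h} we have $|\Xi_i''|\le C\beta\beta_0e^{t-s}$ and $\sum_i|\Xi_i''|\le C(1+\hat d_v)\beta_0e^{t-s}$. These parts therefore contribute $O(\beta\beta_0^2e^{2t})$ in expectation.

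Let $A,B$ be edges occurring in $\Xi_i'$, and put $S=\{v,i\}$. By \eqref{eq:pin}, the expectation of $w_S(w_{A-v}-1)(w_{B-v}-1)$ is $O(\beta)$ if $A\cap B=\{v\}$. For each $A$ there are $O(L)$ other choices of $B$, and for these it is $O(e^{bs})$. Hence $\E[w_S(\Xi'_i)^2]\le C\beta D^{-1}\sum_{A\ni v}c_A(i)^2$. For $i\ne v$ we have $w_v\one[i\in U]=e^{-s}w_S$. So by \eqref{eq:h} these $i$ contribute $O(\beta\beta_0e^{2t-s})$ in total, while $i=v$ contributes $O(\beta\beta_0^2e^{2t})$. As $b\ge2$, all of these bounds are within \eqref{eq:Qgoal}.

\medskip\noindent\textbf{The third term.}
We have
\[
 \Delta\chi_u=-\sum_{i\in R}\frac1D\sum_{B\ni u:\,i\in B-u}(w_{B-u}-w_i)+\mathrm{err}_u,\qquad
 \mathrm{err}_u=\frac1D\sum_{B\ni u}w_{B-u}\bigl(|(B-u)\cap R|-1\bigr)^+ .
\]
Here $0\le\mathrm{err}_u\le r\beta$. Two given vertices leave together at rate at most $\beta$, so the sum of rate times $\mathrm{err}_u$ is $O(\beta\hat d_u)$. By \eqref{eq:avg}, these errors contribute $O(\beta^2)$ to $\E^v\mathcal Q$. The rest contributes at most $r\sum_i\Upsilon_i^2$, where
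\[
 \Upsilon_i=\frac1{D^2}\sum_{(A,u)}\ \sum_{B\ni u:\,i\in B-u}w_{A-v}(w_{B-u}-w_i).
\]
Expand $\sum_i\E[w_v\Upsilon_i^2]$ over pairs of walks $(A_1,u_1,B_1)$ and $(A_2,u_2,B_2)$ from $v$ to a common vertex $i$. Starting from $v$, expose the four edges in an order in which each contains an exposed vertex. Call an edge \emph{closing} if it contains two exposed vertices. If $j$ edges are closing then there are $O(D^{4-j}L^j)$ choices. The four edges then span at least $1+(4-j)b$ vertices. Each monomial has at most $4b+1$ factors, of which at most $jb$ are repeats, so its expectation is $O(e^{jbs})$. Thus the pairs admitting an order with $j\ge2$ contribute $O(\beta^2)$.

In the order $A_1,B_1,A_2,B_2$ the last edge is always closing. Suppose that it is the only one, so that $v,u_1,u_2,i$ are distinct. If $B_2$ contains a vertex of $A_1\cup B_1$ other than $i$, then the order $A_1,B_1,B_2,A_2$ has two closing edges. If $B_2$ contains a vertex of $A_2$ other than $u_2$, then so does the order $A_2,B_2,A_1,B_1$. In the remaining case the term is
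\[
 e^s\,\E\bigl[w_vw_iw_{A_1-v}w_{A_2-v}(w_{B_1-u_1-i}-1)(w_{B_2-u_2-i}-1)\bigr],
\]
with all index sets disjoint. By \eqref{eq:pin} this is $O(e^s\beta)$. There are $O(D^3L)$ such pairs, so they contribute $O(e^s\beta_0\beta)=O(\beta^2)$. This proves \eqref{eq:Qgoal}.
\end{proof}

\section{Reaching the handoff}\label{sec:handoff}

In this section we prove Proposition~\ref{prop:handoff}. Put $\eps=\beta^{2/5}$ and, for $v\in W$,
\[
 M_v=\one[v\in U]\max\bigl(-\eps,\min(\eps,M_v^0)\bigr),\qquad z_v=x_v-M_v,\qquad \EE=\av{\Phi(z)},
\]
with $\Phi$ from Lemma~\ref{lem:energy}. Initially $\EE\le C_1\delta^2\le C_1\beta_0$. We work on an interval $[0,t]$ on which $\EE\le2C_1\beta$, and we improve this bound.

For $Y_v\ge0$, \eqref{eq:pin} gives $\av{\one[v\in U]Y_v}\le C\max_v\E^vY_v$. So Lemma~\ref{lem:approx} gives $\av{M^2}\le C\beta$, and hence $\av{x^2}\le C\beta$. Call $v\in U$ \emph{wild} if $|M_v^0|>\eps/2$. By Lemma~\ref{lem:approx}(a) with $p=40$, this has probability $O(\beta^4)$ under each $\Prb^S$ with $|S|\le r$.

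\subsection{The discrepancy}

Put $\Theta=\E|W\triangle U|/(Nq)$. A vertex $u\in W\cap U$ enters $W\triangle U$ at rate $|x_u|$. A vertex of $U\setminus W$ leaves it at rate $1$, and a vertex $u\in W\setminus U$ leaves it at rate $1+x_u$. Therefore $\Theta'\le\av{|x|}\le\sqrt{(1+\Theta)\av{x^2}}$, which gives
\begin{equation}\label{eq:disc}
 \Theta\le C\sqrt\beta,\qquad \av{|x|}\le C\sqrt\beta .
\end{equation}
By \eqref{eq:pin}, $|U|$ has mean $Nq$ and variance at most $Nq+C\beta(Nq)^2\le C\beta(Nq)^2$. So part (ii) holds on our interval.

For $v\in W$, let $a\rho_v$ be the number of edges through $v$ that lie in exactly one of $W$ and $U$. Then
\[
 \sum_{v\in W}\rho_v\le r\sum_{u\in W\setminus U}(1+x_u)+r\sum_{u\in U\setminus W}(2+|y_u|).
\]
Also $\rho_v\le4+|x_v|+\one[v\in U]|y_v|$, so $\rho_v^2\le C(\rho_v+x_v^2+\one[v\in U]y_v^2)$. Hence
\begin{equation}\label{eq:rho}
 \av\rho+\av{\rho^2}\le C\sqrt\beta .
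\end{equation}

\subsection{The energy estimate}

Write $\LL^v$ for the drift and $\mathcal Q^v$ for the variance rate, counting only transitions that keep $v$ in $W$. As $v$ leaves $W$ at rate $1+x_v$, Taylor's theorem gives
\begin{equation}\label{eq:dynkin}
 \EE'\le\bigl\langle-x_v\Phi(z_v)+\Phi'(z_v)\LL^vz_v+C\mathcal Q^vz_v\bigr\rangle .
\end{equation}

\noindent\textbf{The drift.}
An edge $A\subseteq W$ through $v$ is destroyed, while $v$ is kept, at rate $\sum_{u\in A-v}(1+x_u)-O(\beta)$. So $\LL^vx_v=-(\T x)_v+O(\beta(1+x_v))$. Put $\bar g_v=\one[v\in U](\PP g)_v$. We claim that
\begin{equation}\label{eq:forcing}
 \av{(\T M-\bar g)^2}\le C\beta^{1.3},\qquad \av{(\LL^vM_v+\bar g_v)^2}\le C\beta^{1.3}.
\end{equation}
For the first bound, if $v\notin U$ then $|(\T M)_v|\le b\eps\rho_v$. If $v\in U$ then
\[
 |(\T M)_v-(\PP g)_v|\le b\eps\rho_v+|F_v|+\frac1D\sum_{(A,u)}w_{A-v}|M_u^0|\,\one[u\text{ is wild}].
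\]
The last two terms have $\|\cdot\|_{2,v}$-norm $O(\beta)$, by Lemma~\ref{lem:approx} and \eqref{eq:avg}. By \eqref{eq:rho} we have $\eps^2\av{\rho^2}\le C\beta^{1.3}$.

In the second bound only $v\in U$ contribute. If $v$ is not wild then no jump reaches the truncation, as $r\beta\le\eps/2$. So \eqref{eq:dM} gives
\[
 \LL^vM_v+(\PP g)_v=\LL^vy_v-x_v^-M_v=O(\beta\hat d_v+\eps|x_v|).
\]
If $v$ is wild then $|\LL^vM_v|\le C(1+\hat d_v+|(\PP g)_v|)$, and by Cauchy--Schwarz such vertices contribute $O(\beta^2)$. This proves \eqref{eq:forcing}. Consequently
\begin{equation}\label{eq:zdrift}
 \LL^vz_v=-(\T z)_v+f_v,\qquad \av{f^2}\le C\beta^{1.3}.
\end{equation}

\noindent\textbf{The variance rate.}
Split the jump of $z_v$ as
\[
 \bigl(\Delta x_v-\one[v\in U]\Delta y_v\bigr)+\bigl(\one[v\in U]\Delta y_v-\Delta M_v\bigr).
\]
The second bracket vanishes unless $v$ leaves $U$ or is wild. In the first case it is at most $\eps$ and the rate is $x_v^-$. In the second it is at most $2|\Delta y_v|$. So it contributes $O(\eps^2\av{|x|}+\beta^2)$.

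The first bracket is at most $2r\beta$ in absolute value. It is also at most $1/a$ times the number of edges $A\ni v$ for which exactly one of the statements $A\subseteq W$ and $A\subseteq U$ ceases to hold. This happens at rate at most $\sum_{u\in A}|x_u|$ if $A\subseteq W\cap U$. The rate is at most $r+\sum_{u\in A}|x_u|$ if $A$ lies only in $W$, and at most $r$ if $A$ lies only in $U$. So the first bracket contributes at most $C\beta\av{\rho+(1+x)|x|}\le C\beta^{1.5}$. Altogether $\av{\mathcal Q^vz_v}\le C\beta^{1.3}$.

\begin{proof}[Proof of Proposition~\ref{prop:handoff}(i) and (ii)]
Apply Lemma~\ref{lem:energy} to $\Gamma[W]$, with $m_v=1$ and $H_A=1/a$. With \eqref{eq:dynkin} and \eqref{eq:zdrift} it gives
\[
 \EE'\le(b+C\eps)\EE+C\sqrt\EE\,\beta^{0.65}+C\beta^{1.3}\le b\EE+C\beta^{1.15}.
\]
Hence $\EE\le C_1\delta^2e^{bt}+C\beta^{1.15}$. For small $\beta_*$ this is at most $\frac32C_1\beta$. By continuity our assumption on $\EE$ holds for as long as $\beta\le\beta_*$, and so do all the estimates above.
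\end{proof}

\subsection{The unstable directions}

\begin{proof}[Proof of Proposition~\ref{prop:handoff}(iii)]
By \eqref{eq:forcing} it suffices to show that $N^{-1}\sum_v\E^v(\PP g)_v^2\to0$. We have $(\PP g)_v=\int_0^th_v\cdot dw$, where $h_v=\PP^2e^{-(t-s)\PP}\one_v$. Under $\Prb^v$ its drift is $O(\beta_0e^t)$. Let $\mathcal Q_v$ be its variance rate under $\Prb$, which bounds that under $\Prb^v$. Fix a constant $T$, and note that $t\to\infty$. By \eqref{eq:hvar} we have $\int_T^t\E^v\mathcal Q_v\,ds\le C\beta_0e^{2t-T}$.

For $s\le T$ we use $\E^v\mathcal Q_v\le e^T\E\mathcal Q_v$. Call a transition \emph{full} if it removes all $r$ vertices of a selected edge from $U$. By \eqref{eq:psd}, full transitions contribute to $\mathcal Q_v$ at most
\[
 e^{(b+2)s}\,h_v\cdot(\PP+1+\delta)h_v
 \le C_T\|\PP\one_v\|_2^2\,\sup_{\lambda\ge0}\lambda e^{-2(t-s)(\lambda-1-\delta)}
 \le\frac{C_T\beta_0e^{2t}}{t-T}.
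\]
Here we used the spectral theorem for the positive semidefinite matrix $\PP+1+\delta$. The other transitions have total rate at most $|W\triangle U|+\sum_{u\in W}|x_u|$. By \eqref{eq:disc}, the expectation of this rate is at most $C_TN\sqrt{\beta_0}$. Since $h_v(i)=h_i(v)$, \eqref{eq:h} shows that each such transition has squared jumps summing over $v$ to $O(\beta_0e^{2t})$. Therefore
\[
 \frac1N\sum_v\E^v(\PP g)_v^2\le C\beta_0e^{2t}\Bigl(t^2\beta_0+e^{-T}+\frac{C_T}{t-T}+C_T\sqrt{\beta_0}\Bigr).
\]
As $\beta_0e^{2t}\le\beta$, the result follows on letting $\beta_0\to0$ and then $T\to\infty$.
\end{proof}

\section{Survival in the independent model}\label{sec:cover}

In this section we prove Proposition~\ref{prop:cover}. Let $f_{A\to v}(s)\in[1-s,1]$ be the probability that the branch of the cover through $A$ does not by itself cover $v$ before priority $s$. Independence of the branches gives the cavity equations \cite[Proposition~3.6]{Keevash}: for $s<1$,
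\begin{equation}\label{eq:cavity}
 m_v=\prod_{A\ni v}f_{A\to v},\qquad \frac{d}{ds}f_{A\to v}=-\prod_{u\in A-v}\frac{m_u}{f_{A\to u}} .
\end{equation}

\subsection{The exact equations}

Fix $0<\theta<1/2$ and consider $s\le1-\theta$. Constants may now depend on $\theta$. In this section $a$ is fixed, and we put
\[
 t=\frac{\log(1+bas)}b,\qquad q=e^{-t},\qquad \beta=\frac{e^{bt}}a=\frac{ds}{dt}\le b+1,\qquad \eps=a^{-3/8}.
\]
Thus $t\le C\log a$ and $\int(\eps+\beta+\sqrt\beta)\,dt\le C$. Define
\[
 H_A=\beta\prod_{u\in A}\frac{m_u}{f_{A\to u}},\qquad p_{A,v}=\frac{H_A}{m_v},\qquad \omega_A=\sum_{u\in A}p_{A,u}.
\]
Let $x$ and $\T$ be given by the weights $m_v,H_A$ as in Lemma~\ref{lem:energy}. At $t=0$ we have $m_v=1$ and $p_{A,v}=1/a$, so they agree with those in the proposition, which we now call $x(0)$ and $\T_0$. Also $p_{A,v}\le\beta/f_{A\to v}$, so $\omega_A\le C\beta$.

With primes denoting derivatives in $t$, \eqref{eq:cavity} gives $(\log f_{A\to v})'=-p_{A,v}$, and hence
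\begin{equation}\label{eq:exact}
 (\log m_v)'=-1-x_v,\qquad (\log p_{A,v})'=\omega_A-\sum_{u\in A-v}x_u .
\end{equation}
The numbers $M_v$ do not depend on time, so $z=x-M$ satisfies
\begin{equation}\label{eq:zcav}
 z_v'=-(\T z)_v-(\T M)_v+\sum_{A\ni v}p_{A,v}\omega_A .
\end{equation}
Write $\av f=(nq)^{-1}\sum_vm_vf_v$ and $\EE=\av{\Phi(z)}$. Let $\psi(t)$ be the supremum of $\EE/\beta$ on $[0,t]$, so that $\psi(0)\le Ca^{-0.1}$. We work on an interval on which $\psi\le1$. Since $\av1'=-\av x$ and $\av{|x|}\le\eps\av1+\sqrt{\av1\psi\beta}$, we have
\begin{equation}\label{eq:mass}
 \av1\le C,\qquad \av{|x|}\le C(\eps+\sqrt{\psi\beta}),\qquad \av{x^2}\le C(\eps^2+\beta).
\end{equation}

\subsection{The two error terms}

First we bound $\T M$. Put $\rho_v=\sum_{A\ni v}|p_{A,v}-1/a|$, so that $|(\T M)_v-(\T_0M)_v|\le b\eps\rho_v$. By \eqref{eq:exact}, \eqref{eq:mass} and $x_v\ge-1$,
\[
 \av\rho'\le\av\rho+C\av{(1+x)(|x|+\beta)}\le\av\rho+C\eps e^{bt/2}.
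\]
Hence $\av\rho\le Ct\eps e^{bt/2}$. As $m_v\le1$, \eqref{eq:coverhyp} gives $\av{x(0)^2}\le C\eps^2e^t$ and $\av{(\T_0M)^2}\le a^{-1.1}e^t$. Since $\rho_v\le2+x_v+x_v(0)$, we have
\[
 \av{\rho^2}\le C\av{\rho+x^2+x(0)^2}\le C(1+t)\eps e^{bt/2}.
\]
Using $(1+t)\eps^3\le Ca^{-1.1}$, we deduce
\begin{equation}\label{eq:TM}
 \av{(\T M)^2}\le Ca^{-1.1}e^{bt/2}\le Ca^{-0.1}\beta e^{-t}.
\end{equation}

For the last term of \eqref{eq:zcav}, put $J=(nq)^{-1}\sum_AH_A\omega_A^2$, so that $J(0)\le Ca^{-2}$. By \eqref{eq:exact}, the logarithmic derivatives of $H_A/q$ and of $\omega_A$ are both at most $\omega_A+\sum_{u\in A}x_u^-$. For large $a$ we have $x_u^-\le1/(3r)+Cz_u^2\one[x_u<0]$. Also $\sum_{A\ni u}H_A\le m_u$ when $x_u<0$. Therefore $J'\le(1+C\beta)J+C\beta^2\EE$, which gives
\[
 J\le C(a^{-2}e^t+\beta^3\psi)\le C\beta(a^{-1}e^{-t}+\beta^2\psi).
\]
If $x_v>1$ then $|z_v|\sum_Ap_{A,v}\omega_A\le C\beta z_v^2$. Applying Cauchy--Schwarz to the other vertices, we obtain
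\begin{equation}\label{eq:omega}
 \Bigl\langle|z_v|\sum_{A\ni v}p_{A,v}\omega_A\Bigr\rangle\le C\beta\EE+C\sqrt{J\EE}.
\end{equation}

\subsection{Bootstrap}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
By \eqref{eq:exact} we have $\EE'=\av{-x\Phi(z)+\Phi'(z)z'}$. Lemma~\ref{lem:energy} and \eqref{eq:zcav}, \eqref{eq:TM}, \eqref{eq:omega} give
\[
 (\EE/\beta)'\le C(\eps+\beta)\psi+Ce^{-t/2}\sqrt{a^{-0.1}\psi}
 \le C(\eps+\beta+e^{-t/2})\psi+Ca^{-0.1}e^{-t/2}.
\]
By Gronwall's inequality $\psi\le Ca^{-0.1}$. So for large $a$ the assumption $\psi\le1$ persists until $s=1-\theta$. There \eqref{eq:mass} gives $\av x=o(1)$ and $\av1=1+o(1)$ as $a\to\infty$. Thus
\[
 \sum_vm_v(1-\theta)=(1+o(1))nq,\qquad q=(1+ba(1-\theta))^{-1/b}.
\]
Finally, $-\frac d{ds}\sum_vm_v=r\sum_A\prod_{u\in A}(m_u/f_{A\to u})$ is nonincreasing in $s$, as each factor is a product of nonincreasing functions. At $s=1-\theta$ it equals $nq\av{1+x}/\beta\le(1+o(1))nq$, because $\beta\ge b(1-\theta)\ge1$. So $\sum_vm_v$ decreases by at most $(1+o(1))\theta nq$ on $[1-\theta,1]$. Taking $\theta$ small in terms of $\eta$ completes the proof.
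\end{proof}

\section{Slow vertices and short cycles}\label{sec:slow}

We return to the notation of Section~\ref{sec:main}, with $\Gamma$ as in Theorem~\ref{thm:sharp}. Call $v\in W_t$ \emph{slow} if $\int_0^tx_v^-\,ds>K$. Let $X_t$ and $Y_t$ be the numbers of vertices of $W_t$ that are slow and not slow.

While $S\subseteq W$, it is hit at a rate $\lambda_S\ge\sum_{v\in S}(1-x_v^-)-|S|^2\beta$. The process $\one[S\subseteq W_t]\exp(\int_0^t\lambda_S)$ is a martingale, so
\begin{equation}\label{eq:notslow}
 \Prb(S\subseteq W_t\text{ and no vertex of }S\text{ is slow})\le C(e^Kq)^{|S|}.
\end{equation}
As $Nq\ge1$, all moments of $Y_t/(Nq)$ are bounded for fixed $K$.

For $0<\gamma\le0.1$, put $I_s=\sum_{v\in W_s}x_v^-\one[x_v^->2\beta^\gamma]$. Each vertex counted here has $|x_v-M_v|\ge x_v^-/2$. So, if $K$ is large in terms of $\gamma$,
\begin{equation}\label{eq:I}
 X_t\le\frac2K\int_0^tI_s\,ds,\qquad \E I_s\le2Nq\beta^{-\gamma}\av{(x-M)^2}.
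\end{equation}
Take $\gamma=0.1$. Since $q\beta^{0.9}$ increases exponentially in time, Proposition~\ref{prop:handoff}(i) gives
\begin{equation}\label{eq:X}
 \E X_t\le CNq/K .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:prune}]
First delete all edges at vertices that are slow or have degree greater than $K$ in $\Gamma[W_t]$. By Proposition~\ref{prop:handoff}, the squared degrees have expected sum $O(a^2Nq)$. With \eqref{eq:X} and Cauchy--Schwarz, this shows that we delete $O_a(Nq/\sqrt K)$ edges in expectation. Choose $K$ so that this is at most $\xi Nq/2$.

Next delete every remaining edge that meets another in at least two vertices. In $\Gamma$ there are $O(NDL)$ such pairs, each spanning at least $r+1$ vertices. By \eqref{eq:notslow}, the expected number that remain is $O_K(NDLq^{r+1})=O_K(NaLq^2)=o(Nq)$.

What is left is linear, so a shortest cycle in it is loose: it has $\ell\ge3$ edges spanning $\ell b$ vertices. In $\Gamma$ there are $O_\ell(ND^{\ell-1}L)$ loose cycles of length $\ell$. The expected number that remain is $O_{K,\ell}(Na^{\ell-1}Lq^b)=o(Nq)$. Deleting an edge from each of those with $\ell\le R$ completes the proof.
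\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:UI}]
Stop when $a$ reaches a fixed value. Then $Z_\Gamma\le X_t+Y_t$ and $Nq=(ba)^{1/b}NQ$. For each $K$ the variables $Y_t/(NQ)$ are bounded in $L^4$. By \eqref{eq:X}, $X_t/(NQ)$ is uniformly small in $L^1$ when $K$ is large. This proves the first statement.

Under the stronger hypothesis, $\delta^2\le D^{-1-c}$ for large $D$, so $\delta^2e^{bt}\le\beta^{1+c}$. Take $\gamma=\min(c,0.15)/4$, and fix $K$ large in terms of $\gamma$. Constants may now depend on both. By \eqref{eq:I} and Proposition~\ref{prop:handoff}(i) we have $\E I_s\le CNq\beta^{1+3\gamma}$. As $I_s\le X_s+Y_s$, we have $I_s\le X_s+\min(I_s,Y_s)$. H\"older's inequality gives
\[
 \E\min(I_s,Y_s)^2\le(\E I_s)^{1-\gamma}\bigl(\E Y_s^{1+1/\gamma}\bigr)^\gamma\le C(Nq)^2\beta^{1+\gamma}.
\]
So by \eqref{eq:I},
\[
 \|X_t\|_2\le\frac2K\int_0^t\bigl(\|X_s\|_2+CNq\beta^{(1+\gamma)/2}\bigr)\,ds .
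\]
The function $q\beta^{(1+\gamma)/2}$ grows exponentially at rate at least $\gamma$, and we may assume $2/K\le\gamma/2$. Gronwall's inequality therefore gives $\|X_t\|_2\le CNq\beta^{(1+\gamma)/2}$. Hence $\|X_t/(NQ)\|_2=O_L(a^{-\gamma/2})$, which is uniformly small when $a$ is large. As $Y_t/(NQ)$ is bounded in $L^4$ for each $a$, the second statement follows.
\end{proof}

\part{Application to hypergraph removal}

\section{Arbitrary hosts and extremal examples}

\subsection{The removal theorem}

Let $F$ be a fixed $k$-graph with $r\ge3$ edges and no isolated vertices. The $F$-removal process on a $k$-graph $H$ deletes the edges of a uniformly random copy of $F$ until none remains. Let $H_{\mathrm{fin}}$ be the terminal $k$-graph. This process is random greedy matching in the $r$-graph on $E(H)$ formed by the edge sets of the copies of $F$. So Theorem~\ref{thm:sharp} gives the following, with no balance assumption on $F$ and no pseudorandomness assumption on $H$.

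\begin{corollary}\label{cor:removal}
Suppose that $D\to\infty$, that every edge of $H$ lies in $D+o(\sqrt D)$ copies of $F$, and that any two edges lie in a bounded number of copies. Then
\[
 \frac{e(H_{\mathrm{fin}})}{e(H)((r-1)D)^{-1/(r-1)}}\longrightarrow1\quad\text{in }L^1 .
\]
The convergence holds in $L^2$ if the degree error is $O(D^{1/2-c})$ for some $c>0$.
\end{corollary}

The condition on pairs of edges is automatic for $F=K_{k+1}^{(k)}$. In particular, triangle removal leaves $(1+o(1))e(H)/\sqrt{2D}$ edges in any graph $H$ whose edges all lie in $D+o(\sqrt D)$ triangles. For $H=K_n$ this is the value $n^{3/2}/(2\sqrt2)$ of \cite{OpenAI,Keevash}. For $H=K_{n,n,n}$ it is $3n^{3/2}/\sqrt2$.

Theorem~\ref{thm:sharp} also applies to hypergraphs in which every edge lies on a short cycle. In every Steiner triple system of order $n$, random greedy matching leaves $(1+o(1))\sqrt n$ points uncovered with high probability. In every Latin square of order $n$, a random greedy partial transversal has $n-(1+o(1))\sqrt{n/2}$ cells with high probability.

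\subsection{Sharpness}

For $r=3$, the degree error $o(\sqrt D)$ in Theorem~\ref{thm:sharp} cannot be replaced by $O(\sqrt D)$. We use a linear version of the tripartite example in \cite[Section~2]{Keevash}. Take two copies of $\mathbb Z_n$ and a copy of a set $T\subseteq\mathbb Z_n$ of size $n-\lceil2\sqrt n\rceil$. Let the edges be the triples $(i,j,i+j)$ with $i+j\in T$. This $3$-graph is linear, with degrees $|T|$ and $n$. Every matching leaves at least $4\sqrt n$ vertices, whereas $N(2D)^{-1/2}\sim3\sqrt{n/2}$.

The order of magnitude in Theorem~\ref{thm:upper} is also best possible. Take a regular linear $r$-graph of large degree and repeat each edge $L$ times. This does not change the process, so by Theorem~\ref{thm:sharp} the expected leave has order $N(L/D)^{1/b}$.

\end{document}
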